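\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newcommand{\A}{\mathfrak A}\newcommand{\B}{\mathfrak B}\newcommand{\fC}{\mathfrak C}
\newcommand{\D}{\mathfrak D}\newcommand{\E}{\mathfrak E}\newcommand{\F}{\mathfrak F}
\newcommand{\G}{\mathfrak G}\newcommand{\I}{\mathfrak I}\newcommand{\J}{\mathfrak J}
\newcommand{\N}{\mathfrak N}\newcommand{\Q}{\mathfrak Q}\newcommand{\R}{\mathfrak R}
\newcommand{\T}{\mathfrak T}\newcommand{\Z}{\mathfrak Z}
\newcommand{\X}{\mathsf X}\newcommand{\Y}{\mathsf Y}\newcommand{\U}{\mathsf U}
\newcommand{\V}{\mathsf V}\newcommand{\W}{\mathsf W}\newcommand{\sP}{\mathsf P}
\newcommand{\sO}{\mathsf O}\newcommand{\sZ}{\mathsf Z}\newcommand{\sF}{\mathsf F}
\newcommand{\LL}{\mathbb L}\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\uK}{\underline K}
\newcommand{\cE}{\mathscr E}\newcommand{\cB}{\mathscr B}
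\DeclareMathOperator{\Prim}{Prim}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Inv}{Inv}\newcommand{\ev}{\mathrm{ev}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[$K$-theoretic classification]{$K$-theoretic classification of non-simple purely infinite $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a universal multicoefficient theorem for ideal related $KK$-theory over an arbitrary second countable space. It follows that separable, nuclear, stable, $\mathcal O_\infty$-stable $C^\ast$-algebras whose ideals satisfy the UCT are classified by a $K$-theoretic invariant, with no restriction on the primitive ideal space. The same invariant classifies $\ast$-homomorphisms up to approximate unitary equivalence, and we determine its range.

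For such algebras with real rank zero and finitely many ideals, we show that the $K$-groups of the ideals and a single $\Ext^2$-class form a complete invariant, whereas the total $K$-theory of all subquotients does not.
\end{abstract}

\maketitle

\section{Introduction}

It is the universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS} which turns the Kirchberg--Phillips theorem \cite{Phi} into a statement about $K$-theory. For stable Kirchberg algebras satisfying the UCT, the resulting classification has three parts. The algebras are classified by $K_0$ and $K_1$. All pairs of countable abelian groups occur. Finally, by the multicoefficient theorem of Dadarlat and Loring \cite{DL}, non-zero $\ast$-homomorphisms are classified up to approximate unitary equivalence by $K$-theory with coefficients.

Kirchberg \cite{Kir} removed simplicity from the $KK$-theoretic half of this theory: separable, nuclear, stable, $\mathcal O_\infty$-stable $C^\ast$-algebras with primitive ideal space $\X$ are classified by $KK(\X)$-equivalence. A complete proof is given by Gabe in \cite{GabeOinf}, whose introduction also discusses the remaining problem of replacing $KK(\X)$ by $K$-theory. Rørdam \cite{Ror} had solved this problem for algebras with one non-trivial ideal, and Meyer and Nest \cite{MN2} did so for finite, linearly ordered ideal lattices, using the $K$-theory of all subquotients. They also showed that this invariant fails for a space with four points, and Bentmann and Köhler \cite{BK} determined the few finite spaces for which it works. Further classes were treated in \cite{Ben,BM}. For infinite spaces, Dadarlat and Meyer \cite{DM} introduced $E(\X)$-theory, and proved a multicoefficient theorem when $\X$ is compact, metrisable and totally disconnected. Gabe's lifting theorems \cite{Gabe} show that $E(\X)$ may be used in place of $KK(\X)$ for classification. Recently Bunke \cite{Bunke} described an $\infty$-categorical version of $E(\X)$-theory in terms of (co)sheaves, when $\X$ is locally compact Hausdorff or is a union of finite open sets.

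In this paper we obtain all three parts of the classification for arbitrary primitive ideal spaces. Ordinary $K$-theory with coefficients consists of the groups $K_0(\D\otimes\A)$, where $\D$ is nuclear, satisfies the UCT and has finitely generated $K$-theory. We allow the coefficient algebra $\D$ to have ideals as well, and record the groups
\[
K_0(\D_1\otimes\I_1+\dots+\D_n\otimes\I_n),
\]
where the $\D_j$ are suitable ideals in $\D$ and the $\I_j$ are ideals in $\A$. The only operations are those induced by $\ast$-homomorphisms of coefficient algebras. Together with the ideal lattice, this is our invariant $\Inv(\A)$. For separable, nuclear, stable, $\mathcal O_\infty$-stable $C^\ast$-algebras whose ideals satisfy the UCT, we prove the following.
\begin{itemize}
\item Every isomorphism $\Inv(\A)\to\Inv(\B)$ is induced by an isomorphism $\A\to\B$. There is also a unital version (Theorem \ref{t:class}).
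\item Every morphism $\Inv(\A)\to\Inv(\B)$ is induced by a $\ast$-homomorphism, which is unique up to approximate unitary equivalence (Theorem \ref{t:maps}).
\item Over the primitive ideal space of any separable, nuclear $C^\ast$-algebra, the range consists of the countable, exact modules satisfying the axioms of a cosheaf (Theorem \ref{t:range}).
\end{itemize}
By the recent preprint \cite{OAI}, which we do not use, $\mathcal O_\infty$-stability is here the same as pure infiniteness.

The invariant is large, and we do not describe its operations by generators and relations. The second result shows, however, that it contains exactly the information which is preserved by approximate unitary equivalence. For real rank zero one can often use much less. If there are finitely many ideals, or if the subquotients have torsion-free $K_1$, then the algebras are classified by the $K$-groups of their ideals and one class in $\Ext^2(K_0,K_1)$ (Theorem \ref{t:rr0}). We also give two non-isomorphic algebras of real rank zero with four primitive ideals, which are not distinguished by the total $K$-theory of their subquotients.

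The proofs take place over a space $\Y\supseteq\X$ of filters, over which the functors $K_0(\A(\U))$ become representable. Gabe's lifting theorem identifies $KK(\X)$ with $E(\Y)$. Once coefficient algebras are shown to have duals over $\Y$, the multicoefficient theorem follows from the telescope argument of Adams and Neeman \cite{Adams,Nee}. For the range we must return from $\Y$ to $\X$. We do this by representing $K$-theory classes on inverse limits of finite complexes.

Meyer and Nest observed in \cite[Section 2.9]{MN1} that general actions of $\X$ can be regarded as algebras over a larger space. The connection between Brown--Adams representability and universal coefficient theorems in $KK$-theory is developed by Dell'Ambrogio, Stevenson and \v S\v tov\'\i\v cek \cite{DSS}. For finite $\X$, an abstract form of Theorem \ref{t:umct} follows from that theory.

\section{$E$-theory over a space of filters}

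Ideals are always closed and two-sided. All $C^\ast$-algebras are separable, except for multiplier algebras and algebras of bounded functions or sequences. We write $\otimes$ for the maximal tensor product, $S\A=C_0((0,1),\A)$, $\mathbb O(\X)$ for the lattice of open subsets of $\X$, and $\mathbb I(\A)$ for the ideal lattice of $\A$.

An \emph{$\X$-$C^\ast$-algebra} is a $C^\ast$-algebra $\A$ with an order preserving map $\mathbb O(\X)\to\mathbb I(\A)$, $\U\mapsto\A(\U)$. It is \emph{lower} (resp.~\emph{upper}) \emph{semicontinuous} if this map preserves all infima (resp.~suprema), and \emph{continuous} if it preserves both. It is \emph{monotone continuous} if the map preserves infima and increasing suprema, and \emph{tight} if the map is a lattice isomorphism. It is a \emph{$C^\ast$-algebra over $\X$} if the map preserves suprema and finite infima. If $\A$ is lower semicontinuous and $a\in\A$, then $\U_a$ denotes the smallest open set with $a\in\A(\U_a)$.

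\subsection{Preliminaries on $E$-theory}

For a second countable space $\sZ$, let $\cE(\sZ)$ be the category of $C^\ast$-algebras over $\sZ$ with morphism groups $E(\sZ;\A,\B)$. We use the following facts from \cite[Section 2 and Theorem 3.10]{DM}.

\begin{itemize}
\item[(E1)] Every half-exact, $C^\ast$-stable homotopy functor factors uniquely through $\cE(\sZ)$. This category is triangulated, with $S^2\cong id$. Its exact triangles are those isomorphic to triangles of extensions, and countable direct sums are coproducts.
\item[(E2)] A morphism is invertible if it induces an $E$-equivalence $\A(\W)\to\B(\W)$ for every open set $\W$.
\item[(E3)] Let $\alpha\in E(\sZ;\A,\B)$ be given by an approximately equivariant asymptotic morphism $(\phi_t)$ from $\A_0=S\A\otimes\mathbb K$ to $\B_0=S\B\otimes\mathbb K$. Then
\[
\G_\phi=\{(a,f)\in\A_0\oplus C_b([0,\infty),\B_0):\|f(t)-\phi_t(a)\|\to0\},
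\]
with the coordinatewise action, is a $C^\ast$-algebra over $\sZ$, and there is an extension
\begin{equation}\label{eq:G}
0\to C_0([0,\infty),\B_0)\to\G_\phi\xrightarrow{q}\A_0\to0.
\end{equation}
The map $q$ is invertible in $\cE(\sZ)$, and $S\alpha\otimes id_{\mathbb K}=[\ev_0][q]^{-1}$.
\end{itemize}

By (E3), a cone of $\alpha$ is, up to suspension, the mapping cone of $\ev_0$. So it can be chosen nuclear if $\A$ and $\B$ are nuclear. If they are also continuous, then so is this cone, since $\A_0$ and $\B_0$ are continuous \cite[Lemma 4.9]{Gabe} and the actions are defined coordinatewise.

The \emph{homotopy colimit} of a sequence $\A_1\to\A_2\to\cdots$ in $\cE(\sZ)$ is the cone of $1-\mathrm{shift}$ on $\bigoplus\A_n$. Compatible morphisms out of the $\A_n$ factor through it. A homological functor which preserves direct sums takes it to the direct limit.

\begin{lemma}\label{l:natural}
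Let $\mathscr C$ be a full subcategory of $\cE(\sZ)$ which is closed under extensions, and under tensoring with $\mathbb K$, $M_2(C(\mathbb S^2))$, $C_0((0,1))$ and $C_0([0,\infty))$. A family of homomorphisms between two additive functors on $\mathscr C$ is natural, provided it is natural for equivariant $\ast$-homomorphisms.
\end{lemma}
\begin{proof}
Consider the class of morphisms for which the family is natural. It is closed under differences, compositions and inverses. It contains $x$ whenever it contains $j$ and $jx$ for a split monomorphism $j$. By (E3) it contains $Sx$, and hence $S^2x$, for every $x$. It remains to show that it contains the Bott isomorphism $\D\to S^2\D$. The composition of this with the split monomorphism $S^2\D\to M_2(C(\mathbb S^2))\otimes\D$ is the difference of the $\ast$-homomorphisms $p\otimes-$ and $e_{11}\otimes-$, where $p$ is the Bott projection.
\end{proof}

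For $z\in\sZ$, let $\CC_z$ be $\CC$ with $\CC_z(\W)\neq0$ exactly when $z\in\W$. Suppose that $z$ has a smallest open neighbourhood $\W_z$. An asymptotic morphism from $S\CC_z\otimes\mathbb K$ to $\B_0$ is then approximately equivariant if and only if it is equivalent to one with values in $\B_0(\W_z)$. Hence $\alpha\mapsto\alpha_\ast[1]$ is an isomorphism
\begin{equation}\label{eq:point}
E(\sZ;\CC_z,\B)\cong K_0(\B(\W_z)).
\end{equation}

\subsection{The space of filters}

Let $\X$ be second countable. Fix a countable basis $\LL$ which contains $\emptyset$ and $\X$, and is closed under finite unions and intersections. Let $\Y$ be the set of filters in $\LL$, that is, of non-empty, upward closed subsets which are closed under finite intersections. We include the improper filter $\LL$. The sets $\widehat\U=\{y\in\Y:\U\in y\}$, for $\U\in\LL$, satisfy $\widehat\U\cap\widehat\V=\widehat{\U\cap\V}$, and form a basis for a topology on $\Y$.

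We write $\A(\U)$ for $\A(\widehat\U)$. A $C^\ast$-algebra over $\Y$ is the same as a $C^\ast$-algebra with ideals $\A(\U)$, $\U\in\LL$, such that
\[
\A(\X)=\A,\qquad\A(\U\cap\V)=\A(\U)\cap\A(\V).
\]
Indeed, as primitive ideals are prime, $\mathfrak p\mapsto\{\U:\A(\U)\not\subseteq\mathfrak p\}$ is then a continuous map $\Prim\A\to\Y$. In particular, $C^\ast$-algebras over $\X$ and monotone continuous $\X$-$C^\ast$-algebras are $C^\ast$-algebras over $\Y$. For maps out of these, equivariance and approximate equivariance need only be checked on $\LL$, so they mean the same over $\X$ and over $\Y$. Thus $\cE(\X)$ is a full triangulated subcategory of $\cE(\Y)$.

The filter generated by $\U\in\LL$ has the smallest neighbourhood $\widehat\U$. Let $\CC_\U$ be $\CC$ placed at this filter, so that $\CC_\U(\V)\ne0$ exactly when $\U\subseteq\V$. By \eqref{eq:point},
\begin{equation}\label{eq:CU}
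E(\Y;\CC_\U,\B)\cong K_0(\B(\U)).
\end{equation}

The $E$-theoretic bootstrap class is the smallest triangulated subcategory of ordinary $E$-theory which contains $\CC$ and is closed under countable direct sums. A nuclear $C^\ast$-algebra belongs to it if and only if it satisfies the UCT. Let $\cB\subseteq\cE(\Y)$ consist of those $\A$ for which $\A(\U)$ is in this class for all $\U\in\LL$. It is a triangulated subcategory closed under countable direct sums, so idempotents split in $\cB$.

\begin{lemma}\label{l:invertible}
A morphism $\A\to\B$ in $\cB$ is invertible if it induces isomorphisms $K_\ast(\A(\U))\to K_\ast(\B(\U))$ for all $\U\in\LL$.
\end{lemma}
\begin{proof}
Let $\fC$ be the cone. Each $\fC(\widehat\U)$ is in the bootstrap class and has trivial $K$-theory, so it is $E$-equivalent to zero. If $\W$ is a union of $n$ basic open subsets of $\Y$, then so is $\W\cap\widehat\U$, and $\fC(\W\cup\widehat\U)/\fC(\W)\cong\fC(\widehat\U)/\fC(\W\cap\widehat\U)$. By induction, $\fC(\W)$ is $E$-equivalent to zero for every finite union $\W$ of basic sets. By the Milnor sequence for inductive limits, the same holds for all open $\W$. Now apply (E2).
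\end{proof}

The next result is \cite[Theorem 6.2]{Gabe} with a weaker assumption on the domain, and the proof is the same.

\begin{proposition}[Cf.~Gabe]\label{p:KKE}
Let $\A$ be a nuclear, monotone continuous $\X$-$C^\ast$-algebra, and $\B$ a nuclear $C^\ast$-algebra over $\X$. Then the natural map
\[
KK(\X;\A,\B)=KK(\Y;\A,\B)\to E(\Y;\A,\B)
\]
is an isomorphism.
\end{proposition}
\begin{proof}
The two $KK$-groups have the same cycles and homotopies. By \cite[Theorem 5.2]{DM}, it suffices to show that every approximately $\Y$-equivariant asymptotic morphism $\phi$ from $\A_0$ to $\B_0$ is equivalent to an equivariant, completely positive, contractive one, and likewise for homotopies.

Give $\G_\phi$ the coordinatewise action of $\X$. The map $\G_\phi(\U)\to\A_0(\U)$ is onto for $\U\in\LL$, and so for all open $\U$ by monotone continuity. Hence \eqref{eq:G} is an extension of nuclear $\X$-$C^\ast$-algebras with upper semicontinuous ideal and lower semicontinuous quotient. By \cite[Theorem 5.7]{Gabe}, such an extension has an equivariant completely positive splitting, which can be taken contractive by the proof of \cite[Lemma 2.6]{Gabe}. Its second coordinate is the required map. For homotopies, replace $\B$ by $C([0,1],\B)$.
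\end{proof}

\section{$K$-theory with ideal related coefficients}

In this section we define the invariant, and show that each of its groups is represented by an object of $\cB$. Let $L$ be a partially ordered set. It will always be $\LL$, $\mathbb O(\X)$ or $\mathbb I(\A)$.

\begin{definition}
A \emph{coefficient over $L$} is a nuclear $C^\ast$-algebra $\D$ with a map $\lambda\colon\Prim\D\to L$ taking finitely many values, called \emph{labels}, such that
\begin{itemize}
\item[(1)] $\{\lambda\geq\U\}$ is open for every $\U\in L$,
\item[(2)] for every $\U\in L$, the subquotient of $\D$ corresponding to $\lambda^{-1}(\U)$ satisfies the UCT and has finitely generated $K$-theory.
\end{itemize}
The ideal corresponding to $\{\lambda\ge\U\}$ is denoted by $\D^\U$. A \emph{homomorphism of coefficients} is a $\ast$-homomorphism $\phi\colon\D\to\D'$ with $\phi(\D^\U)\subseteq\D'^{\,\U}$ for all $\U$. We write $\CC[\U]$ for $\CC$ with label $\U$.
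\end{definition}

Let $\sF\subseteq L$ be a finite set containing the labels of $\D$ and $\D'$, with the upward closed subsets as open sets. Then $\D$ and $\D'$ are $C^\ast$-algebras over $\sF$, and $E(\sF;\D,\D')$ does not depend on the choice of $\sF$. These are the morphism groups of a category $\Lambda_L$. An order preserving map $r\colon L\to L'$ induces a functor $r_\ast\colon\Lambda_L\to\Lambda_{L'}$, which replaces $\lambda$ by $r\circ\lambda$ and preserves extensions.

\begin{lemma}\label{l:Lambda}
The category $\Lambda_L$ is triangulated. Up to isomorphism, every object is obtained from the $\CC[\U]$ by finitely many suspensions and cones. If $L$ is countable, then $\Lambda_L$ has countably many isomorphism classes and countable morphism groups.
\end{lemma}
\begin{proof}
A morphism in $\cE(\sF)$ between coefficients has a nuclear cone. It satisfies (2), because passing to a subquotient is an exact functor. So $\Lambda_L$ is a directed union of triangulated categories.

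Listing larger labels first gives a finite composition series of $\D$ whose subquotients have one label each. By the UCT, a subquotient with label $\U$ is isomorphic to a finite direct sum of copies of $\CC[\U]$, cones of integer multiples of $id_{\CC[\U]}$, and suspensions of these. This proves the second claim. By induction and \eqref{eq:point}, all morphism groups are finitely generated, and the last claim follows.
\end{proof}

A \emph{$\Lambda_L$-module} is an additive functor from $\Lambda_L$ to abelian groups. It is \emph{countable} if its values are countable, and \emph{exact} if it takes exact triangles to exact sequences. By Lemma \ref{l:natural}, a module map is just a family of group homomorphisms which is natural for homomorphisms of coefficients.

\begin{definition}
Let $\A$ be a $C^\ast$-algebra with an order preserving map $L\to\mathbb I(\A)$. For a coefficient $\D$ over $L$, put
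\[
\D\boxtimes\A=\sum_{\U}\D^\U\otimes\A(\U)\subseteq\D\otimes\A,\qquad K(\A;\D)=K_0(\D\boxtimes\A).
\]
We write $\uK(\A)$ for the functor $\D\mapsto K(\A;\D)$.
\end{definition}

It suffices to sum over the labels of $\D$, so $\D\boxtimes\A$ is an ideal. The formula makes sense for every $C^\ast$-algebra $\D$ over $\sF$. The maximal tensor product is exact, ideal lattices are distributive, and $(\I\otimes\J)\cap(\I'\otimes\J')=(\I\cap\I')\otimes(\J\cap\J')$ for ideals. Hence $\boxtimes$ preserves extensions in either variable. It also commutes with direct sums, suspension, stabilisation and tensoring with $C([0,1])$. By (E1), $\uK(\A)$ is a countable, exact $\Lambda_L$-module. For $L=\LL$, each $K(-;\D)$ is likewise a homological functor on $\cE(\Y)$ preserving direct sums. The actions of $\Lambda_\LL$ and $\cE(\Y)$ commute, by Lemma \ref{l:natural} applied in each variable.

\begin{example}\label{e:MV}
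We have $K(\A;S^i\CC[\U])=K_i(\A(\U))$. If $\D=\mathcal O_{n+1}$ has the single label $\U$, then $K(\A;\D)=K_0(\A(\U);\ZZ/n)$.

Let $\J_{\U,\V}$ be $C([0,1])$ with label $\U$ at $0$, $\V$ at $1$, and $\U\cup\V$ elsewhere. For $\A$ over $\Y$ or over $\X$,
\[
\J_{\U,\V}\boxtimes\A=\{f\in C([0,1],\A(\U\cup\V)):f(0)\in\A(\U),\ f(1)\in\A(\V)\}.
\]
The functions with values in $\A(\U)+\A(\V)$ form an ideal, whose quotient by $C([0,1],\A(\U\cap\V))$ is a direct sum of two cones. So the unital homomorphism $\CC[\U\cap\V]\to\J_{\U,\V}$ induces an isomorphism on $K_\ast(-\boxtimes\A)$ if and only if
\begin{equation}\label{eq:MV}
K_\ast\big(\A(\U\cup\V)/(\A(\U)+\A(\V))\big)=0.
\end{equation}
\end{example}

From now on $\Lambda$ means $\Lambda_\LL$.

\begin{proposition}\label{p:dual}
For every $\D\in\Lambda$ there are $\D^\vee\in\cB$ and $u\in K(\D^\vee;\D)$ such that the maps
\[
E(\Y;\D^\vee,\A)\to K(\A;\D),\qquad\Lambda(\D,\D')\to K(\D^\vee;\D'),
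\]
given by acting on $u$, are bijective for all $\A\in\cE(\Y)$ and $\D'\in\Lambda$.
\end{proposition}
\begin{proof}
Write $H_\D=K(-;\D)$ and $h_\fC=E(\Y;\fC,-)$. We first show that $H_\D$ is represented by an object of $\cB$. For $\CC[\U]$ this is \eqref{eq:CU}, and it passes to suspensions because $H_{S\D}=H_\D\circ S$. By Lemma \ref{l:Lambda} we may therefore assume that there is an exact sequence
\[
h_{\fC_1}\to h_{\fC_2}\to H_\D\to h_{\fC_3}\to h_{\fC_4},\qquad\fC_i\in\cB.
\]
Completing $\fC_4\to\fC_3$ to a triangle shows that the kernel of the last map is the cokernel of a map between functors represented in $\cB$. Representable functors are projective, so the horseshoe lemma gives an exact sequence
\[
h_{\fC''}\xrightarrow{f^\ast}h_{\fC'}\xrightarrow{w}H_\D\to0,
\]
with $f\colon\fC'\to\fC''$ in $\cB$ and $w\in H_\D(\fC')$. Choose a triangle $\fC\xrightarrow{g}\fC'\xrightarrow{f}\fC''$. As $f_\ast w=0$, we have $w=g_\ast v$ for some $v\in H_\D(\fC)$. As $fg=0$, the map $g^\ast$ descends to a map $H_\D\to h_\fC$, and this is a right inverse of $v\colon h_\fC\to H_\D$. Thus $H_\D$ is represented by a retract $\D^\vee\in\cB$ of $\fC$. Let $u$ be the universal element.

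By the Yoneda lemma, the second map in the statement is
\begin{equation}\label{eq:ff}
\Lambda(\D,\D')\to\Nat(H_\D,H_{\D'})=E(\Y;\D'^\vee,\D^\vee).
\end{equation}
Consider the class of $\D$ for which this is bijective for all $\D'$. It contains $\CC[\U]$, by \eqref{eq:point} for the space $\sF$, since $\D'\boxtimes\CC_\U=\D'^{\,\U}$. It is closed under suspension, since $S$ is an autoequivalence of both $\Lambda$ and $\cE(\Y)$. By the five lemma and Lemma \ref{l:Lambda}, it remains to show that the right side of \eqref{eq:ff} is cohomological in $\D$.

A triangle $\D_1\to\D_2\to\D_3$ induces morphisms $\D_3^\vee\xrightarrow{f}\D_2^\vee\xrightarrow{g}\D_1^\vee$. Exactness of $H_{\D_1}\to H_{\D_2}\to H_{\D_3}$ says that $gf=0$, and that every morphism out of $\D_2^\vee$ which annihilates $f$ factors through $g$. This applies to the morphism from $\D_2^\vee$ to the cone of $f$. So if $\xi\colon\D'^\vee\to\D_2^\vee$ satisfies $g\xi=0$, then $\xi$ vanishes in that cone, and hence factors through $f$.
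\end{proof}

\section{The universal multicoefficient theorem}

Proposition \ref{p:dual} says that $\uK(\D^\vee)$ is the projective module $\Lambda(\D,-)$. In this section we build all of $\cB$ from these objects.

\begin{lemma}\label{l:telescope}
Let $M$ be a countable, exact $\Lambda$-module. There is a sequence $\D_1\leftarrow\D_2\leftarrow\cdots$ in $\Lambda$ such that the homotopy colimit $\Z\in\cB$ of $\D_1^\vee\to\D_2^\vee\to\cdots$ satisfies $\uK(\Z)\cong M$. If $M=\uK(\A)$ with $\A\in\cB$, then $\Z\cong\A$.
\end{lemma}
\begin{proof}
Consider the category of pairs $(\D,m)$ with $m\in M(\D)$, whose morphisms preserve the chosen elements. It is cofiltered. Indeed, $(\D\oplus\D',(m,m'))$ maps to both $(\D,m)$ and $(\D',m')$. Given $x,y\colon(\D,m)\to(\D',m')$, exactness lets us lift $m$ to the fibre of $x-y$, and the resulting morphism equalises $x$ and $y$.

By Lemma \ref{l:Lambda}, this category is essentially countable, so it has a cofinal sequence $(\D_1,m_1)\leftarrow(\D_2,m_2)\leftarrow\cdots$. A functor is the colimit of the representable functors indexed by its elements, and therefore
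\[
M\cong\varinjlim\Lambda(\D_k,-)\cong\varinjlim\uK(\D_k^\vee)\cong\uK(\Z).
\]
If $M=\uK(\A)$, then the $m_k$ are compatible morphisms $\D_k^\vee\to\A$. They give a morphism $\Z\to\A$ inducing the above isomorphism, and Lemma \ref{l:invertible} applies.
\end{proof}

\begin{theorem}\label{t:umct}
Let $\X$ be second countable. Let $\A$ be a nuclear, monotone continuous $\X$-$C^\ast$-algebra such that $\A(\U)$ satisfies the UCT for all $\U\in\LL$, and let $\B$ be a nuclear $C^\ast$-algebra over $\X$. There is a short exact sequence, natural in $\B$,
\[
0\to\Ext^1_\Lambda(\uK(\A),\uK(S\B))\to KK(\X;\A,\B)\to\Hom_\Lambda(\uK(\A),\uK(\B))\to0,
\]
where the surjection is given by the functor $\uK$. The same sequence computes $E(\X;\A,\B)$ for all $C^\ast$-algebras $\A$ and $\B$ over $\X$ with $\A\in\cB$.
\end{theorem}
\begin{proof}
In both cases the middle group is $E(\Y;\A,\B)$, using Proposition \ref{p:KKE} in the first case. Lemma \ref{l:telescope} gives a triangle $\bigoplus\D_k^\vee\to\bigoplus\D_k^\vee\to\A$, and $\uK$ takes it to a projective resolution
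\[
0\to\bigoplus\Lambda(\D_k,-)\to\bigoplus\Lambda(\D_k,-)\to\uK(\A)\to0.
\]
Apply $E(\Y;-,\B)$ to the triangle, and $\Hom_\Lambda(-,\uK(\B))$ to the resolution. In both cases the first map induces
\begin{equation}\label{eq:shift}
1-\mathrm{shift}\colon\prod_kK(\B;\D_k)\to\prod_kK(\B;\D_k).
\end{equation}
Its kernel is thus $\Hom_\Lambda(\uK(\A),\uK(\B))$ and its cokernel is $\Ext^1_\Lambda(\uK(\A),\uK(\B))$. The long exact sequence of the triangle gives the result.
\end{proof}

We next remove the dependence on the basis. Call a $\Lambda_{\mathbb O(\X)}$-module $M$ \emph{continuous} if $\varinjlim M(S^i\CC[\U_n])\to M(S^i\CC[\U])$ is an isomorphism for $i=0,1$ whenever $\U_n$ increases to $\U$. The module $\uK(\A)$ is continuous if the action on $\A$ preserves increasing suprema.

\begin{lemma}\label{l:basis}
Let $M$ and $N$ be $\Lambda_{\mathbb O(\X)}$-modules with $M$ continuous. Every $\Lambda$-module map $M\to N$ extends uniquely to a $\Lambda_{\mathbb O(\X)}$-module map.
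\end{lemma}
\begin{proof}
Write $\LL=\{\V_1,\V_2,\dots\}$, and put $r_n(\U)=\bigcup\{\V_j:j\le n,\ \V_j\subseteq\U\}$. The identity maps $r_{n\ast}\D\to r_{n+1\ast}\D\to\D$ are homomorphisms of coefficients, and are natural in $\D$. The map $\varinjlim M(r_{n\ast}\D)\to M(\D)$ is bijective for $\D=S^i\CC[\U]$. We only apply the lemma to exact $M$, and we make this part of the meaning of \emph{continuous}. The map is then bijective for all $\D$, by Lemma \ref{l:Lambda} and the five lemma. The maps $M(r_{n\ast}\D)\to N(r_{n\ast}\D)\to N(\D)$ therefore define an extension, and it is the only one.
\end{proof}

\section{The classification theorems}

In a complete lattice, $x$ is \emph{compactly contained} in $y$, written $x\Subset y$, if every family whose supremum dominates $y$ has a finite subfamily whose supremum dominates $x$. A map $\mathbb I(\A)\to\mathbb I(\B)$ is a \emph{$Cu$-morphism} if it preserves suprema and $\Subset$. Every ideal is the supremum of the ideals compactly contained in it, and every $\ast$-homomorphism $\phi$ induces the $Cu$-morphism $\I\mapsto\overline{\B\phi(\I)\B}$; see \cite[Section 2]{GabeO2}.

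\begin{definition}
The invariant $\Inv(\A)$ consists of the lattice $\mathbb I(\A)$ and the $\Lambda_{\mathbb I(\A)}$-module $\uK(\A)$. A \emph{morphism} $(\Phi,\kappa)\colon\Inv(\A)\to\Inv(\B)$ consists of a $Cu$-morphism $\Phi\colon\mathbb I(\A)\to\mathbb I(\B)$ and group homomorphisms
\[
\kappa_\D\colon K(\A;\D)\to K(\B;\Phi_\ast\D)
\]
which are natural for homomorphisms of coefficients. A $\ast$-homomorphism $\phi$ induces a morphism $\Inv(\phi)$, with $\kappa_\D=K_0(id_\D\otimes\phi)$.
\end{definition}

A $\ast$-homomorphism $\phi\colon\A\to\B$ is \emph{$\X$-full} if $\phi(a)$ generates the ideal $\B(\U_a)$ for every $a\in\A$. We need the following special cases of \cite[Theorems E, F and G]{GabeOinf}; see also \cite{Kir}.

\begin{theorem}[Kirchberg, Gabe]\label{t:KG}
Let $\A$ be a nuclear, monotone continuous $\X$-$C^\ast$-algebra. Let $\B$ be a nuclear, $\mathcal O_\infty$-stable $C^\ast$-algebra over $\X$, whose action preserves $\Subset$.
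\begin{itemize}
\item[$(i)$] Every element of $KK(\X;\A,\B)$ is the class of an $\X$-full $\ast$-homomorphism.
\item[$(ii)$] If $\B$ is stable, then $\X$-full $\ast$-homomorphisms with the same class are asymptotically unitarily equivalent, with multiplier unitaries.
\item[$(iii)$] Let $\A$ and $\B$ be tight and $\mathcal O_\infty$-stable. An invertible class is induced by an isomorphism of $\X$-$C^\ast$-algebras if both algebras are stable, or if both are unital and the class maps $[1_\A]$ to $[1_\B]$.
\end{itemize}
\end{theorem}

The use of $\mathbb N\cup\{\infty\}$ in the next proof comes from Pimsner's description of the topology on $KK$-groups; see \cite{Dad}.

\begin{theorem}\label{t:maps}
Let $\A$ be a separable, nuclear $C^\ast$-algebra whose ideals satisfy the UCT, and let $\B$ be separable, nuclear, stable and $\mathcal O_\infty$-stable. Then $\phi\mapsto\Inv(\phi)$ is a bijection from the approximate unitary equivalence classes of $\ast$-homomorphisms $\A\to\B$ onto the morphisms $\Inv(\A)\to\Inv(\B)$.
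\end{theorem}
\begin{proof}
Approximately unitarily equivalent maps induce the same $\Phi$. They also induce the same $\kappa_\D$, since multipliers of $\B$ act as multipliers of the ideal $(\Phi_\ast\D)\boxtimes\B$.

Fix a $Cu$-morphism $\Phi$. Put $\X=\Prim\B$ and identify $\mathbb O(\X)$ with $\mathbb I(\B)$. Let $\A(\U)=\Psi(\U)$ be the largest ideal $\I$ with $\Phi(\I)\subseteq\B(\U)$. Being right adjoint to $\Phi$, the map $\Psi$ preserves infima. If $\U_\mu$ increases to $\U$ and $\I\Subset\Psi(\U)$, then $\Phi(\I)\Subset\B(\U)$, so $\I\subseteq\Psi(\U_\mu)$ for some $\mu$. Hence $\A$ is a monotone continuous $\X$-$C^\ast$-algebra. As $\B(\U_a)=\Phi(\overline{\A a\A})$, a $\ast$-homomorphism is $\X$-full exactly when it induces $\Phi$.

The $\Lambda_{\mathbb O(\X)}$-module of this $\X$-$C^\ast$-algebra is $\D\mapsto K(\A;\Psi_\ast\D)$. The functor $\Phi_\ast$ is left adjoint to $\Psi_\ast$, with identity maps as unit and counit. So morphisms $(\Phi,\kappa)$ correspond bijectively to $\Lambda_{\mathbb O(\X)}$-module maps, via the compositions
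\[
K(\A;\Psi_\ast\D)\xrightarrow{\kappa}K(\B;\Phi_\ast\Psi_\ast\D)\to K(\B;\D).
\]
By Lemma \ref{l:basis} these correspond to $\Lambda$-module maps $\uK(\A)\to\uK(\B)$. For $\X$-full $\phi$, the morphism $\Inv(\phi)$ corresponds to $\uK(\phi)$. Existence now follows from Theorems \ref{t:umct} and \ref{t:KG}$(i)$.

For uniqueness, let $\phi$ and $\psi$ be $\X$-full with $\uK(\phi)=\uK(\psi)$. Then $[\phi]-[\psi]$ lies in the $\Ext^1$-term of Theorem \ref{t:umct}, so it is represented by a sequence $(z_k)\in\prod_kK(S\B;\D_k)$. Let
\[
\tilde z_k=(\underbrace{z_k,\dots,z_k}_{k},0,0,\dots)\in\bigoplus_{n}K(S\B;\D_k)=K(Sc_0(\B);\D_k).
\]
The sequence $(\tilde z_k)$ defines an element $\eta\in KK(\X;\A,c_0(\B))$. Finitely supported sequences lie in the image of \eqref{eq:shift}, so $(\ev_n)_\ast\eta=[\phi]-[\psi]$ for every $n$.

Let $\B'=C(\mathbb N\cup\{\infty\})\otimes\B$. Its action is the $Cu$-morphism induced by $b\mapsto1\otimes b$, so it preserves $\Subset$. By Theorem \ref{t:KG}$(i)$, there is an $\X$-full $\theta\colon\A\to\B'$ whose class is the sum of $[1\otimes\psi]$ and the image of $\eta$. The maps $\theta_n=\ev_n\circ\theta$ are $\X$-full, with $[\theta_n]=[\phi]$ for $n\in\mathbb N$ and $[\theta_\infty]=[\psi]$. By Theorem \ref{t:KG}$(ii)$, each $\theta_n$ is approximately unitarily equivalent to $\phi$, and $\theta_\infty$ to $\psi$. As $\theta_n\to\theta_\infty$ in point-norm, $\phi$ and $\psi$ are approximately unitarily equivalent.
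\end{proof}

\begin{theorem}\label{t:class}
Let $\A$ and $\B$ be separable, nuclear, $\mathcal O_\infty$-stable $C^\ast$-algebras whose ideals satisfy the UCT, and let $(\Phi,\kappa)\colon\Inv(\A)\to\Inv(\B)$ be an isomorphism. Suppose that both algebras are stable, or that both are unital and $\kappa_{\CC[\A]}[1_\A]=[1_\B]$. Then $(\Phi,\kappa)$ is induced by an isomorphism $\A\to\B$.
\end{theorem}
\begin{proof}
Use $\Phi$ to regard both algebras as tight over $\X=\Prim\A$. By Theorem \ref{t:umct} and Lemma \ref{l:basis}, $\kappa$ is induced by an element of $KK(\X;\A,\B)$. This element is invertible by Lemma \ref{l:invertible} and Proposition \ref{p:KKE}. Apply Theorem \ref{t:KG}$(iii)$.
\end{proof}

\section{The range of the invariant}

In this section $\X=\Prim\N$ for a nuclear $C^\ast$-algebra $\N$. We replace $\N$ by $\N\otimes\mathcal O_2$, so that $\N$ is zero in $\cE(\X)$. The space $\X$ is second countable, locally compact and sober.

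\begin{definition}\label{d:cosheaf}
An exact $\Lambda_{\mathbb O(\X)}$-module $M$ is a \emph{cosheaf module} if the following hold for $i=0,1$.
\begin{itemize}
\item[(a)] $M(S^i\CC[\emptyset])=0$.
\item[(b)] $M(S^i\CC[\U\cap\V])\to M(S^i\J_{\U,\V})$ is an isomorphism for all $\U$ and $\V$.
\item[(c)] $M$ is continuous.
\end{itemize}
An object $\Z\in\cB$ is \emph{$\X$-local} if $\uK(\Z)$ satisfies these conditions whenever all open sets involved belong to $\LL$.
\end{definition}

By Example \ref{e:MV}, $\uK(\A)$ is a cosheaf module for every $C^\ast$-algebra $\A$ over $\X$. By the five lemma, the $\X$-local objects form a triangulated subcategory of $\cB$. We will show that each of them is isomorphic to a tight, nuclear $C^\ast$-algebra over $\X$.

\subsection{Commutative generators}

A \emph{labelled complex} is a compact, metrisable space $\sP$ with a map $\ell\colon\sP\to\LL$ having two properties. First, $\{\ell\subseteq\W\}$ is open for every $\W\in\LL$. Second, there are open sets $\emptyset=\sO_0\subseteq\dots\subseteq\sO_m=\sP$ such that each \emph{cell} $\sO_j\setminus\sO_{j-1}$ is homeomorphic to some $\mathbb R^d$, and $\ell$ is constant on it. We make $C(\sP)$ a $C^\ast$-algebra over $\Y$ by $C(\sP)(\W)=C_0(\{\ell\subseteq\W\})$. Let $\I_{\U,\V}$ be the algebra obtained in this way from $[0,1]$, with label $\U$ at $0$, $\V$ at $1$, and $\U\cap\V$ elsewhere.

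\begin{lemma}\label{l:interval}
If $\Z$ is $\X$-local, then the unital map $\CC_{\U\cup\V}\to\I_{\U,\V}$ induces an isomorphism on $E_\ast(\Y;-,\Z)$.
\end{lemma}
\begin{proof}
It suffices to prove this with $\Z$ replaced by each subquotient $\G$ of the series
\[
0\subseteq\Z(\U)\subseteq\Z(\U)+\Z(\V)\subseteq\Z(\U\cup\V)\subseteq\Z.
\]
For the last two subquotients, $K_\ast(\G(\W))=0$ when $\W$ is $\U\cap\V$, $\U$, $\V$ or $\U\cup\V$, by \eqref{eq:MV}. As $\I_{\U,\V}$ is an extension of $\CC_\U\oplus\CC_\V$ by $S\CC_{\U\cap\V}$, both groups vanish by \eqref{eq:CU}.

For $\G=\Z(\U)$ we have $\G(\V)=\G(\U\cap\V)$ and $\G(\U\cup\V)=\G(\U)$. The kernel of $\ev_0\colon\I_{\U,\V}\to\CC_\U$ is the mapping cone of $\CC_\V\to\CC_{\U\cap\V}$. So the first equality shows that $\ev_0$ induces an isomorphism on $E_\ast(\Y;-,\G)$. The second shows the same for the composition $\CC_{\U\cup\V}\to\I_{\U,\V}\to\CC_\U$, and the claim follows for this $\G$. The remaining subquotient satisfies the same equalities with $\U$ and $\V$ interchanged.
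\end{proof}

\begin{proposition}\label{p:comm}
Let $\Z$ be $\X$-local, $\U\in\LL$ and $\xi\in K_0(\Z(\U))$. There are a compact, metrisable space $\sP$, a continuous map $p\colon\sP\to\U\subseteq\X$, and $\alpha\in E(\Y;C(\sP),\Z)$ with $\alpha_\ast[1]=\xi$ in $K_0(\Z(\U))$. Here $C(\sP)$ is a $C^\ast$-algebra over $\X$ via $p$.
\end{proposition}
\begin{proof}
A \emph{refinement} of a labelled complex $(\sP,\ell)$ is a labelled complex $(\sP',\ell')$ with a continuous map $q\colon\sP'\to\sP$ such that $\ell'(t)\subseteq\ell(q(t))$ for all $t$. The map $q^\ast\colon C(\sP)\to C(\sP')$ is then equivariant. We claim that any $\alpha\in E(\Y;C(\sP),\Z)$ factors through a refinement which fulfils any prescribed one of the following tasks.
\begin{itemize}
\item[(a)] $\ell'(t)\neq\emptyset$ for all $t$.
\item[(b)] For given $\V_1,\V_2\in\LL$: if $\ell(q(t))\subseteq\V_1\cup\V_2$, then $\ell'(t)\subseteq\V_1$ or $\ell'(t)\subseteq\V_2$.
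\item[(c)] For given $\W\in\LL$: if $\ell(q(t))\subseteq\W$, then $\ell'(t)\Subset\W$.
\end{itemize}

For (a), take the closed subset $\sP'=\{\ell\ne\emptyset\}$. The kernel of $q^\ast$ is an iterated extension of suspensions of $\CC_\emptyset$, so $q^\ast$ induces an isomorphism on $E_\ast(\Y;-,\Z)$.

For (b), let $\sO=\{\ell\subseteq\V_1\cup\V_2\}$. Choose a continuous $r\colon\sP\to[0,1]$ which is non-zero exactly on $\sO$, and put $\sP'=\{(t,s):0\le s\le r(t)\}$ and $q(t,s)=t$. For $t\notin\sO$ let $\ell'(t,0)=\ell(t)$, and for $t\in\sO$ let
\[
\ell'(t,s)=\begin{cases}\ell(t)\cap\V_1,&s=0,\\ \ell(t)\cap\V_1\cap\V_2,&0<s<r(t),\\ \ell(t)\cap\V_2,&s=r(t).\end{cases}
\]
Every point has a neighbourhood whose labels are contained in its own label, and each cell in $\sO$ is replaced by three cells. So this is a refinement. Filter $C(\sP')$ by the sets $q^{-1}(\sO_j)$. On a cell outside $\sO$, the map $q^\ast$ induces the identity. On a $d$-cell in $\sO$ with label $\V$, it induces the $d$-fold suspension of $\CC_\V\to\I_{\V\cap\V_1,\V\cap\V_2}$. By Lemma \ref{l:interval} and the five lemma, $q^\ast$ induces an isomorphism on $E_\ast(\Y;-,\Z)$.

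For (c), local compactness gives sets $\W_k\Subset\W$ in $\LL$ which increase to $\W$. Let $\sP_k$ be $\sP$ with the labels $\ell\cap\W_k$ on $\{\ell\subseteq\W\}$, and $\ell$ elsewhere. This is a refinement with the same cells. The map
\[
\varinjlim E_\ast(\Y;C(\sP_k),\Z)\to E_\ast(\Y;C(\sP),\Z)
\]
is an isomorphism by the five lemma, because on a cell with label $\V\subseteq\W$ it is the isomorphism $\varinjlim K_\ast(\Z(\V\cap\W_k))\to K_\ast(\Z(\V))$. So $\alpha$ factors through some $C(\sP_k)$. This proves the claim.

Let $\sP_0$ be a point with label $\U$, and let $\alpha_0$ correspond to $\xi$ under \eqref{eq:CU}. There are countably many tasks. Performing each of them infinitely often gives refinements $\sP_0\leftarrow\sP_1\leftarrow\cdots$, with labels $\ell_n$, and compatible elements $\alpha_n\in E(\Y;C(\sP_n),\Z)$. Let $\sP=\varprojlim\sP_n$. For $t=(t_n)\in\sP$, the sets $\ell_n(t_n)$ decrease and generate a filter $y_t\in\Y$. The map $t\mapsto y_t$ is continuous, and for the resulting action $C(\sP)(\W)=\varinjlim C(\sP_n)(\W)$ for all $\W\in\LL$. By Lemma \ref{l:invertible}, $C(\sP)$ is the homotopy colimit of the $C(\sP_n)$. Hence the $\alpha_n$ factor through some $\alpha\in E(\Y;C(\sP),\Z)$, and $\alpha_\ast[1]=\xi$.

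It remains to see that each $y_t$ comes from a point of $\X$. Let $\sO_t$ be the union of the sets in $\LL\setminus y_t$. We claim that $\W\in\LL$ belongs to $y_t$ if and only if $\W\not\subseteq\sO_t$. One direction is clear. Suppose that $\W\in y_t$ and $\W\subseteq\sO_t$. By (c), some $\W'\in y_t$ satisfies $\W'\Subset\W$, so $\W'$ is covered by finitely many sets from $\LL\setminus y_t$. This contradicts (a) and (b). Since $y_t$ is a filter, the claim shows that $\X\setminus\sO_t$ is a non-empty, irreducible closed set. It is therefore the closure of a point $p(t)$, and $y_t=\{\W\in\LL:p(t)\in\W\}$. Thus $p$ is continuous, takes values in $\U$, and induces the given action.
\end{proof}

\subsection{Continuous and tight models}

The algebras $C(\sP)$ above need not be lower semicontinuous. We correct this by adding an $\mathcal O_2$-stable ideal.

\begin{lemma}\label{l:cont}
Let $\sP$ be a compact metric space and $p\colon\sP\to\X$ a continuous map. Then $\B=C_0((0,1)\times\sP)$ is isomorphic in $\cE(\X)$ to a nuclear, continuous $C^\ast$-algebra over $\X$.
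\end{lemma}
\begin{proof}
Write $\LL=\{\V_1,\V_2,\dots\}$, and let $\|a\|_x$ be the norm of $a\in\N$ modulo $x\in\Prim\N$. For any neighbourhood $\W$ of $x$, functional calculus gives a positive contraction $h\in\N(\W)$ with $\|h\|_{x'}=1$ for all $x'$ near $x$. By compactness of $\sP$, we may thus for each $n$ choose finitely many points $t_{n,i}\in\sP$ and positive contractions $h_{n,i}\in\N$ such that
\begin{itemize}
\item[(1)] $h_{n,i}\in\N(\V_j)$ whenever $j\le n$ and $p(t_{n,i})\in\V_j$,
\item[(2)] for every $t\in\sP$ there is an $i$ with $d(t,t_{n,i})<1/n$ and $\|h_{n,i}\|_{p(t)}=1$.
\end{itemize}
Let $\N_n=\bigoplus_iC([0,1],\N)$. Define $\ast$-homomorphisms $\phi_n\colon\B\to\N_n$ by $\phi_n(f)_i(s)=f(sh_{n,i},t_{n,i})$, using functional calculus in the first variable. Put
\[
\E=\Big\{(f,(a_n))\in\B\oplus\prod\N_n:\|a_n-\phi_n(f)\|\to0\Big\}.
\]
This is an extension of $\B$ by $\bigoplus\N_n$, so it is nuclear. Let $\E(\U)$ consist of the elements with $a_n\in\N_n(\U)$ for all $n$. This action is lower semicontinuous, and restricts to the usual one on $\bigoplus\N_n$.

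We claim that the image of $\E(\U)$ in $\B$ is $\B(\U)$. If $f\in\B(\V_j)$, then $\phi_n(f)\in\N_n(\V_j)$ for $n\ge j$ by (1), so $f$ lifts to $\E(\V_j)$. By density, the image of $\E(\U)$ contains $\B(\U)$ for all $\U$. Conversely, let $(f,(a_n))\in\E(\U)$ and $p(t)\notin\U$. With $i$ as in (2), the spectrum of $h_{n,i}$ modulo $p(t)$ contains $1$, so
\[
|f(s,t_{n,i})|\le\|\phi_n(f)_i(s)\|_{p(t)}\le\|\phi_n(f)-a_n\|.
\]
Letting $n\to\infty$ gives $f(s,t)=0$. Hence $f\in\B(\U)$.

The actions on the ideal and on the quotient preserve suprema, so the claim shows that the action on $\E$ does too. Finally, $\bigoplus\N_n$ is zero in $\cE(\X)$, so $\E\to\B$ is invertible.
\end{proof}

\begin{proposition}\label{p:cont}
Every $\X$-local object is isomorphic in $\cE(\Y)$ to a nuclear, continuous $C^\ast$-algebra over $\X$.
\end{proposition}
\begin{proof}
Let $\mathscr N$ be the class of objects in $\cB$ which are isomorphic to such an algebra. Its objects are $\X$-local. It is closed under suspensions and countable direct sums, and under cones by the remarks following (E3). By Proposition \ref{p:comm} and Lemma \ref{l:cont}, applied to $\Z$ and $S\Z$, every $\X$-local $\Z$ receives a morphism from an object of $\mathscr N$ which is surjective on $K_\ast(-(\U))$ for all $\U\in\LL$. Call such a morphism a cover.

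Fix $\Z$ and a cover $\R_1\to\Z$. Given $\R_n\to\Z$ with $\R_n\in\mathscr N$, its fibre $\F_n$ is $\X$-local. Choose a cover $\Q_n\to\F_n$, and let $\R_{n+1}\in\mathscr N$ be the cone of $\Q_n\to\F_n\to\R_n$. Then $\R_n\to\Z$ factors through $\R_{n+1}$, and the kernel of $K_\ast(\R_n(\U))\to K_\ast(\Z(\U))$ vanishes in $K_\ast(\R_{n+1}(\U))$. The homotopy colimit of the $\R_n$ belongs to $\mathscr N$, and is isomorphic to $\Z$ by Lemma \ref{l:invertible}.
\end{proof}

The last step is a version of a construction of Kumjian \cite{Kum} and of Harnisch and Kirchberg \cite{HK}; see also \cite{MN1} for finite spaces. Let $H$ be a full, countably generated correspondence over $\A$ with injective left action. Its Toeplitz algebra $\T(H)$ is generated by $\A$ and the creation operators $T_\zeta$ on the Fock module. It is universal for representations of $H$, and $\A\to\T(H)$ is a $KK$-equivalence \cite[Theorems 3.4 and 4.4]{Pim}. It is nuclear if $\A$ is \cite[Theorem 4.6.25]{BO}. Compression to the summand $\A$ of the Fock module is a conditional expectation $\Omega\colon\T(H)\to\A$. As this summand generates the Fock module, $\Omega$ does not vanish on any non-zero ideal.

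\begin{proposition}\label{p:tight}
Every nuclear, continuous $C^\ast$-algebra $\A$ over $\X$ is isomorphic in $\cE(\X)$ to one which is nuclear, tight, stable and $\mathcal O_\infty$-stable.
\end{proposition}
\begin{proof}
Replacing $\A$ by $\A\oplus\N$, we may assume that $\A(\U)\subseteq\A(\V)$ implies $\U\subseteq\V$. Let $(\phi_j)$ be a point-norm dense sequence in the equivariant, completely positive contractions $\A\to\A$, with $\phi_1=id_\A$. Let $H_0=\bigoplus_j\A\otimes_{\phi_j}\A$ be the sum of their Stinespring correspondences. By \cite[Propositions 4.16 and 4.19]{Gabe}, for every positive $a\in\A$ there is an equivariant completely positive map $\phi\colon\A\to\A$ such that $\phi(a)$ generates $\A(\U_a)$. It follows that
\begin{equation}\label{eq:generate}
\{\langle\zeta,a\zeta\rangle:\zeta\in H_0\}\text{ generates the ideal }\A(\U_a).
\end{equation}

Let $H$ be the sum of countably many copies of $H_0$, let $\T=\T(H)$, and let $\T(\U)$ be the ideal generated by $\A(\U)$. By equivariance, $\A(\U)H\subseteq H\A(\U)$. So $H/H\A(\U)$ is a correspondence over $\A/\A(\U)$, and it contains the identity correspondence as a summand. The universal property gives
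\[
\T/\T(\U)\cong\T(H/H\A(\U)).
\]
In particular $\T(\U)\cap\A=\A(\U)$, so $\U\mapsto\T(\U)$ is an order embedding.

Let $\J$ be an ideal in $\T$. For $\zeta\in H_0$, let $\zeta_k$ be its copy in the $k$th summand of $H$. Then $\langle\zeta_k,\eta\rangle\to0$ for every $\eta\in H$. Checking on words in creation operators and their adjoints, we get
\[
T_{\zeta_k}^\ast xT_{\zeta_k}\to\langle\zeta,\Omega(x)\zeta\rangle,\qquad x\in\T.
\]
By \eqref{eq:generate}, $\J$ contains $\A(\U_{\Omega(x)})$ for every positive $x\in\J$. If $\U$ is the union of these open sets, then $\Omega(\J)\subseteq\A(\U)\subseteq\J$. So $\T(\U)\subseteq\J$, and the expectation of $\T(H/H\A(\U))$ vanishes on $\J/\T(\U)$. Hence $\J=\T(\U)$, and $\T$ is tight.

Both $\A\to\T$ and $\A/\A(\U)\to\T/\T(\U)$ are $KK$-equivalences, so $\A(\U)\to\T(\U)$ is an $E$-equivalence. By (E2), $\A\to\T$ is invertible in $\cE(\X)$. The algebra $\T\otimes\mathcal O_\infty\otimes\mathbb K$ is as required.
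\end{proof}

\begin{theorem}\label{t:range}
Let $\X$ be the primitive ideal space of a separable, nuclear $C^\ast$-algebra. Then $\A\mapsto\uK(\A)$ gives a bijection between the isomorphism classes of
\begin{itemize}
\item[$(i)$] separable, nuclear, stable, $\mathcal O_\infty$-stable, tight $\X$-$C^\ast$-algebras whose ideals satisfy the UCT, and
\item[$(ii)$] countable cosheaf modules over $\Lambda_{\mathbb O(\X)}$.
\end{itemize}
\end{theorem}
\begin{proof}
Injectivity is Theorem \ref{t:class}. Let $M$ be a countable cosheaf module. By Lemma \ref{l:telescope}, its restriction to $\Lambda$ is isomorphic to $\uK(\Z)$ for some $\Z\in\cB$, and $\Z$ is $\X$-local. By Propositions \ref{p:cont} and \ref{p:tight}, $\Z$ is isomorphic to a nuclear, tight, stable, $\mathcal O_\infty$-stable algebra $\A$. As $\A\in\cB$, the ideals $\A(\U)$ with $\U\in\LL$ satisfy the UCT, and all other ideals are inductive limits of these. By Lemma \ref{l:basis}, the $\Lambda$-module isomorphism $M\cong\uK(\A)$ and its inverse extend to mutually inverse maps over $\Lambda_{\mathbb O(\X)}$.
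\end{proof}

\section{$C^\ast$-algebras of real rank zero}

In this section we use the space $\Y$ to obtain a smaller invariant. An \emph{$\LL$-module} is a functor from the partially ordered set $\LL$ to abelian groups. Let $K_i^\LL(\A)$ be the module $\U\mapsto K_i(\A(\U))$. The modules $\ZZ_\U=K_0^\LL(\CC_\U)$ are projective generators. If $\Q$ is a countable direct sum of algebras $\CC_\U$, then \eqref{eq:CU} gives
\begin{equation}\label{eq:free}
E(\Y;\Q,\B)\cong\Hom_\LL(K_0^\LL(\Q),K_0^\LL(\B)).
\end{equation}

Given $\A$, choose such a $\Q$ and a triangle $\F\to\Q\xrightarrow{\pi}\A$ with $K_0^\LL(\pi)$ surjective. If $\A$ has real rank zero, then $\pi$ can be given by a sequence of orthogonal projections in $\A\otimes\mathbb K$, and $\F$ is its mapping cone. We have $K_1^\LL(\F)=0$ and an exact sequence
\begin{equation}\label{eq:delta}
0\to K_1^\LL(\A)\to K_0^\LL(\F)\to K_0^\LL(\Q)\to K_0^\LL(\A)\to0.
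\end{equation}
Let $\delta_\A\in\Ext^2_\LL(K_0^\LL(\A),K_1^\LL(\A))$ be its class. By \eqref{eq:free}, any $\alpha\in E(\Y;\A,\B)$ extends to a morphism of the chosen triangles. Hence $K_1^\LL(\alpha)\delta_\A=\delta_\B K_0^\LL(\alpha)$, and $\delta_\A$ is independent of the choices.

Classes of this kind were used by Bentmann and Meyer \cite{BM}, under the assumption that the $K$-theory modules have projective dimension at most two. We make no assumption on their projective dimension.

\begin{lemma}\label{l:pd}
Let $\A$ be a $C^\ast$-algebra over $\X$ of real rank zero. Suppose that $\X$ is finite, or that $K_1(\J/\I)$ is torsion-free for all ideals $\I\subseteq\J$ in $\A$. Then $K_0^\LL(\F)$ has projective dimension at most one.
\end{lemma}
\begin{proof}
Let $L=\{\U_1,\dots,\U_m\}$ be a finite sublattice of $\LL$ containing $\emptyset$ and $\X$, with smaller sets listed first. For $\G$ over $\Y$, put $\G_j=\G(\U_1)+\dots+\G(\U_j)$ and $\G\langle j\rangle=\G_j/\G_{j-1}$. The functor $\G\mapsto\G\langle j\rangle$ is exact. For $\W\in L$, the ideal $\G\langle j\rangle(\W)$ is everything if $\U_j\subseteq\W$, and is zero otherwise.

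By real rank zero, $K_0(\A(\U_j))\to K_0(\A\langle j\rangle)$ is surjective. Hence so is $K_0(\Q\langle j\rangle)\to K_0(\A\langle j\rangle)$. As $\Q\langle j\rangle$ is a direct sum of copies of $\CC$, it follows that $K_1(\F\langle j\rangle)=0$, and that $K_0(\F\langle j\rangle)$ is an extension of a free group by $K_1(\A\langle j\rangle)$. So the restriction of $K_0^\LL(\F)$ to $L$ has a finite filtration with quotients $\ZZ_{\U_j}\otimes K_0(\F\langle j\rangle)$. These have projective dimension at most one. If $\X$ is finite, we take $L=\LL$ and are done.

In the torsion-free case these quotients are flat, so the restriction to $L$ is flat. Inducing from $L$ to $\LL$ preserves flatness, and $K_0^\LL(\F)$ is the direct limit of the induced modules as $L$ increases. So it is flat. It is also countably presented, and countably presented flat modules have projective dimension at most one.
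\end{proof}

\begin{theorem}\label{t:rr0}
Let $\A$ and $\B$ be separable, nuclear, stable, $\mathcal O_\infty$-stable, tight $\X$-$C^\ast$-algebras of real rank zero, whose ideals satisfy the UCT. Suppose that $\X$ is finite, or that all subquotients of $\A$ have torsion-free $K_1$. A pair of isomorphisms $f_i\colon K_i^\LL(\A)\to K_i^\LL(\B)$, $i=0,1$, is induced by an isomorphism of $\X$-$C^\ast$-algebras if and only if $f_1\delta_\A=\delta_\B f_0$.
\end{theorem}
\begin{proof}
We have seen that the condition is necessary. By Lemma \ref{l:pd} and the Eilenberg swindle, $K_0^\LL(\F)$ has a resolution of length one by countable direct sums of modules $\ZZ_\U$. Realise it by morphisms $\Q_1\to\Q_0\to\F$ using \eqref{eq:free}. By Lemma \ref{l:invertible}, $\F$ is the cone of $\Q_1\to\Q_0$. Consequently
\begin{equation}\label{eq:even}
E(\Y;\F,\G)\cong\Hom_\LL(K_0^\LL(\F),K_0^\LL(\G))\quad\text{whenever }K_1^\LL(\G)=0.
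\end{equation}

Let $\F'\to\Q'\to\B$ be the triangle chosen for $\B$. Let $R$ and $R'$ be the kernels of $K_0^\LL(\Q)\to K_0^\LL(\A)$ and $K_0^\LL(\Q')\to K_0^\LL(\B)$. Lift $f_0$ to $g\colon K_0^\LL(\Q)\to K_0^\LL(\Q')$. By dimension shifting, the condition $f_1\delta_\A=\delta_\B f_0$ says that two classes in $\Ext^1_\LL(R,K_1^\LL(\B))$ agree: the push-out of $K_0^\LL(\F)$ along $f_1$, and the pull-back of $K_0^\LL(\F')$ along $g\colon R\to R'$. So there is a map $h\colon K_0^\LL(\F)\to K_0^\LL(\F')$ such that $(f_1,h,g,f_0)$ is a morphism of the sequences \eqref{eq:delta}.

By \eqref{eq:free} and \eqref{eq:even}, $h$ and $g$ lift to morphisms $\F\to\F'$ and $\Q\to\Q'$. The resulting square commutes, by \eqref{eq:even} with $\G=\Q'$. Completing it to a morphism of triangles gives $\alpha\colon\A\to\B$, which induces $f_0$ and $f_1$ by exactness of \eqref{eq:delta}. Now apply Lemma \ref{l:invertible}, Proposition \ref{p:KKE} and Theorem \ref{t:KG}$(iii)$.
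\end{proof}

Finally, we show that ordinary coefficients do not suffice, even in this case. For finite $\X$, let $F\uK(\A)$ consist of the groups $K_\ast(\A(\sZ))$ and $K_\ast(\A(\sZ);\ZZ/n)$, for $n\geq 2$ and all locally closed $\sZ\subseteq\X$, together with all natural transformations between them. We use the diamond space. Its bad behaviour in real rank zero was discovered by Arklint, Restorff and Ruiz \cite{ARR1,ARR2}.

\begin{proposition}
There are non-isomorphic separable, nuclear, stable, $\mathcal O_\infty$-stable $C^\ast$-algebras $\A$ and $\B$ of real rank zero, which are tight over a space with four points and whose ideals satisfy the UCT, such that $F\uK(\A)\cong F\uK(\B)$.
\end{proposition}
\begin{proof}
Let $\X=\{a,b_1,b_2,e\}$, where the smallest neighbourhoods of $a$, $b_i$ and $e$ are $\X$, $\{b_i,e\}$ and $\{e\}$. It is the primitive ideal space of an AF algebra. Put $\Q=\CC_{b_1}\oplus\CC_{b_2}$, and choose triangles in $\cE(\X)$
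\[
\CC_a\xrightarrow{d}\Q\to\G\xrightarrow{\partial}S\CC_a,\qquad\Q\xrightarrow{d'}\CC_e\to\G'\xrightarrow{\partial'}S\Q,
\]
with $d=(1,1)^t$ and $d'=(1,-1)$. All subquotients of $\G$ and $\G'$ over $\X$ have finitely generated, free $K$-groups. As $d'd=0$, we can write $Sd=\partial'w$. Let $g=w\partial\colon\G\to\G'$.

The morphism $g$ has infinite order. Indeed, if $ng=0$, then $nw$ factors through $Sd$. But $E(\X;S\Q,\G')=\bigoplus_iK_1(\G'(\{b_i,e\}))=0$. So $nw=0$, which gives $nd=0$ and $n=0$. On the other hand, $F\uK(g)=0$. For locally closed $\sZ$, the map $g(\sZ)$ vanishes on $K_0$ because $K_0(S\CC_a(\sZ))=0$. It vanishes on $K_1$ because $\partial'g=0$ and $\partial'$ is injective on $K_1$. So $g(\sZ)=0$ by the UCT.

Let $\G_\QQ$ be the homotopy colimit of $\G\xrightarrow{2}\G\xrightarrow{3}\G\to\cdots$. For $\fC=\G$ or $\G'$, the groups $E_\ast(\X;\G,\fC)$ are finitely generated. So the Milnor sequence gives a natural isomorphism
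\[
E(\X;\G_\QQ,S\fC)\cong\Ext(\QQ,\ZZ)\otimes E(\X;\G,\fC).
\]
As $\Ext(\QQ,\ZZ)$ is a non-zero rational vector space, there is $\theta\colon\G_\QQ\to S\G$ with $\varepsilon:=(Sg)\theta\ne0$. We have $F\uK(\theta)=0$, since the groups in $F\uK(\G_\QQ)$ are divisible and those in $F\uK(S\G)$ are finitely generated. Choose triangles
\[
\G\to\A_1\to\G_\QQ\xrightarrow{\theta}S\G,\qquad\G'\to\A\to\G_\QQ\xrightarrow{\varepsilon}S\G',
\]
and a morphism $(g,v,id)$ between them. Both triangles induce short exact sequences on $F\uK$. The map $F\uK(v)$ vanishes on $F\uK(\G)$, so it induces a splitting of the second sequence. Hence $F\uK(\A)\cong F\uK(\B)$, where $\B=\G'\oplus\G_\QQ$.

Suppose that $\A\cong\B$ in $\cE(\X)$. Then $\G_\QQ\to\B\cong\A$ maps each $K$-group isomorphically onto the maximal divisible subgroup, on which $\A\to\G_\QQ$ is an isomorphism. The composition is invertible by Lemma \ref{l:invertible}. This forces $\varepsilon=0$, a contradiction.

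By Propositions \ref{p:cont} and \ref{p:tight}, we may take $\A$ and $\B$ to be nuclear, tight, stable and $\mathcal O_\infty$-stable. The only non-trivial homeomorphism of $\X$ interchanges $b_1$ and $b_2$, and it preserves the class of $\B$ in $\cE(\X)$. So $\A$ and $\B$ are not isomorphic as $C^\ast$-algebras. For $\V\subseteq\U$, the maps $K_0(-(\U))\to K_0(-(\U\setminus\V))$ are surjective for $\G$ and $\G'$, hence for $\B$, and hence for $\A$. For purely infinite $C^\ast$-algebras with finitely many ideals, this is equivalent to real rank zero \cite[Theorem 4.2]{PR}.
\end{proof}

\end{document}
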